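\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\C{\mathbb C}
\def\G{\mathbb G}\def\U{\mathbb U}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\cA{\mathcal A}\def\cD{\mathcal D}\def\ii{\mathrm i}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}\def\tr{\operatorname{Tr}}
\def\dv{\operatorname{div}}\def\dist{\operatorname{dist}}\def\KL{\operatorname{KL}}
\def\Sine{\mathrm{Sine}_\beta}
\def\remark{\noindent{\bf Remark.}\ \ }

\title{\bf Bulk universality for random matrices under convex constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
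\maketitle

\noindent{\small{\bf Abstract:} We show that convexity can replace independence as a source of universal local eigenvalue statistics. First, we condition the $N\times N$ Gaussian orthogonal or unitary ensemble on an arbitrary convex event of probability at least $\exp(-N^2/(\log N)^{20})$, and prove that the local statistics remain those of the sine process at all bulk energies outside a set of vanishing measure. The exponent $2$ is optimal, and a nonconvex event of probability $e^{-O(N\log N)}$ can destroy universality. Second, we prove the same conclusion for every log-concave ensemble with a limiting spectral distribution and bounded Fisher information per entry. This includes the uniform measure on any convex body of matrices that contains a Hilbert--Schmidt ball of the natural radius. We assume no invariance, no decay of correlations, and no bound on the Hessian of the potential.}

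\tableofcontents

\section{Introduction}

Wigner predicted that the eigenvalues of a large disordered matrix, viewed on the scale of their spacing, follow a law that depends only on the symmetry class. For matrices with independent entries this is now a theorem \cite{ESY,EY}. The least singular value is universal as well, as shown by Tao and Vu \cite{TV} for dense matrices and by Che and Lopatto \cite{CL} for sparse ones.

Wigner's prediction was not about independence, and much effort has gone into removing that hypothesis. Che and Lopatto allow exponentially decaying correlations. Bulk universality under decay conditions was proved in \cite{Che,AEK,EKS}. These results need a geometry on the set of entries along which the correlations decay, and a covariance that is bounded below in every direction. Other results use algebraic structure. They cover perturbative several-matrix models \cite{FG} and, very recently, polynomials in independent Wigner matrices \cite{GHW}.

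In high-dimensional probability, the usual substitute for independence is log-concavity. For covariance matrices built from \emph{independent} log-concave vectors, the global law is known \cite{PP}, as are edge statistics in the unconditional case \cite{BX} and local laws \cite{FMPW,MM}. We know of no general result on local statistics when the matrix as a whole is a log-concave vector, for instance a uniform point in a convex body of matrices.

This paper proves two such results. Theorem \ref{t:cond} says that the local statistics of a Gaussian ensemble survive conditioning on any convex event whose probability is not smaller than $e^{-N^2}$, up to a logarithmic loss in the exponent. The event may consist of any number of equalities and inequalities, in any directions, and its boundary may be curved. Theorem \ref{t:pot} is not perturbative. It treats all convex potentials whose gradient has the same order of magnitude as in the Gaussian case.

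The standard tools do not apply to these ensembles. There is no Dyson equation with a known self-energy. The Dirichlet form relative to the Gaussian ensemble, which drives the method of \cite{ESY}, is infinite for a conditioned measure. We instead verify the microscopic loop equations, which characterize the sine process by a theorem of Bourgade and Huang \cite{BH}. The difficulty is that the constraints exert an unknown force on the eigenvalues, and this force might oscillate on the scale of their spacing.

Our main observation is that convexity bounds this force in terms of a \emph{macroscopic} displacement of the matrix. Such a displacement is a Lipschitz function of the eigenvectors, however rapidly it oscillates in the spectrum. It can therefore be controlled by transport inequalities on the unitary group, which operate at speed $N^2$. We borrow from \cite{RZ} the idea of using mutual information to control an adaptively chosen object, and from \cite{ALMT} the computation of the trace of the derivative of a metric projection by Gaussian integration by parts.

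\section{Overview and main results}

We fix $\beta\in\{1,2\}$ and let $\cH$ be the space of $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices. Its real dimension is $n$, its inner product is $\langle X,Y\rangle=\tr XY$, and $|X|$ is the Hilbert--Schmidt norm. We set $\gamma=\beta N/2$ and let $\G$ be the Gaussian measure on $\cH$ with density proportional to $e^{-\gamma|X|^2/2}$. A matrix $X\in\cH$ has eigenvalues $\lambda_1\le\dots\le\lambda_N$ and eigenvectors $u_i$, and we write
\[
\mu_N=\frac1N\sum_i\delta_{\lambda_i},\qquad m_N(z)=\frac1N\sum_i\frac1{\lambda_i-z}.
\]
The process $\Sine$ is the bulk limit of $\G$, normalized to have intensity $1/\pi$. Constants $C$ never depend on $N$, and $N$ is always large.

\begin{defn}\label{d:univ}
Suppose that $\mu_N$ converges weakly in probability to a deterministic probability measure $\rho(x)\,dx$. We say that $(X_N)$ is \emph{universal in the bulk} if, for every nonnegative $f\in C_c(\R)$,
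\[
\lim_{N\to\infty}\int\Big|\E\, e^{-\sum_i f(\pi\rho(E)N(\lambda_i-E))}-\E\, e^{-\sum_{x\in\Sine}f(x)}\Big|\,\rho(E)\,dE=0.
\]
\end{defn}

The absolute value is inside the integral. This is therefore convergence at a fixed energy, for all energies outside a set of $\rho$-measure $o(1)$. At these energies, in particular, the rescaled least singular value of $X_N-E$ has the same limit law as for $\G$.

\begin{thm}\label{t:cond}
Let $K_N\subset\cH$ be closed convex sets with
\[
\G(K_N)\ge\exp\big(-N^2/(\log N)^{20}\big),
\]
and let $X_N$ have law $\G(\,\cdot\mid K_N)$. Then $\mu_N$ converges to the semicircle law, and $(X_N)$ is universal in the bulk.
\end{thm}

\begin{thm}\label{t:pot}
Let $X_N$ have density proportional to $e^{-\gamma V_N}$, where $V_N\colon\cH\to\R$ is convex and
\begin{equation}\label{e:fisher}
\E|\nabla V_N(X_N)|^2\le CN.
\end{equation}
Suppose that $\mu_N$ converges weakly in probability to a deterministic probability measure. Then this measure has a density $\rho\in L^3(\R)$, and $(X_N)$ is universal in the bulk.
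\end{thm}

Under $\G$, the left side of \eqref{e:fisher} is $N+O(1)$. So the condition says that the Fisher information per entry is bounded. We record two consequences.

\begin{cor}\label{c:body}
Fix $c>0$, and let $X_N$ be uniform on a convex body $K_N\subset\cH$ containing $\{|X|\le c\sqrt N\}$. If $\mu_N$ converges weakly in probability to a deterministic probability measure, then this measure has a density and $(X_N)$ is universal in the bulk.
\end{cor}

\begin{cor}\label{c:lin}
Set $\delta=(\log N)^{-22}$. Let $S_N\subset\cH$ be an affine subspace of codimension at most $\delta N^2$, with $\dist(0,S_N)^2\le\delta N$. Let $\G_S$ be $\G$ conditioned on $S_N$, and let $K_N\subset S_N$ be closed and convex with $\G_S(K_N)\ge e^{-\delta N^2}$. Then the ensemble $\G_S(\,\cdot\mid K_N)$ is universal in the bulk.
\end{cor}

\remark We comment on the hypotheses.

First, Theorem \ref{t:cond} is sharp up to logarithms. The matrices with two diagonal blocks of size $\lfloor N/2\rfloor$ and $\lceil N/2\rceil$ form a subspace, and a thin neighborhood of it has probability $e^{-O(N^2\log N)}$. Conditioning on this neighborhood gives a superposition of two independent sine processes. The exceptional set of energies is also unavoidable, since $N$ linear constraints on the first row force an eigenvalue at any prescribed point.

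Second, convexity is needed in both theorems. The event that every eigenvalue lies within $N^{-2}$ of its classical location has Gaussian probability $e^{-O(N\log N)}$, and it produces a lattice. A matrix with Haar eigenvectors and the eigenvalues of the Gaussian symplectic ensemble satisfies \eqref{e:fisher}, but has the wrong statistics.

Third, the assumption that $\mu_N$ converges is mild. If $\E|X_N|^2\le CN$ and the covariance of $X_N$ is bounded in operator norm, then the Poincar\'e inequality of \cite{Kla} shows that $m_N(z)$ concentrates. Every subsequence then has a further subsequence along which $\mu_N$ converges.

Finally, we do not treat all isotropic log-concave measures. Bodies that are far from Gaussian and have a large surface area, such as a rotated cube or simplex, are covered by neither theorem.\medskip

Both proofs establish an approximate integration by parts formula for vector fields that move only the eigenvalues. This is done in Section \ref{s:cond} for Theorem \ref{t:cond} and in Section \ref{s:pot} for Theorem \ref{t:pot}. Section \ref{s:loop} converts such a formula into convergence to $\Sine$, and Section \ref{s:cor} proves the corollaries.

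\subsection{Proof of Theorems \ref{t:cond} and \ref{t:pot}}\label{s:proof}

We first introduce the objects that appear in the proof. In both theorems $X=X_N$ has a density, so its spectrum is almost surely simple.

A \emph{spectral field} is a $C^1$ map $\theta\colon\cH\to\cH$ that commutes with conjugation by orthogonal ($\beta=1$) or unitary ($\beta=2$) matrices. If $X$ has simple spectrum, then $\theta(X)=\sum_i\theta_iu_iu_i^*$, where the $\theta_i$ are functions of $\lambda=(\lambda_1,\dots,\lambda_N)$. In the eigenbasis of $X$, the derivative $D\theta$ multiplies the off-diagonal entry $(i,j)$ by
\[
\theta_{ij}=\frac{\theta_i-\theta_j}{\lambda_i-\lambda_j},
\]
and acts on the diagonal entries by the matrix $(\partial_j\theta_i)$. Hence
\begin{equation}\label{e:div}
\dv\theta=\sum_i\partial_i\theta_i+\beta\sum_{i<j}\theta_{ij}.
\end{equation}
With the convention $\theta_{ii}=0$, we set
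\[
\|\theta\|_*=\sup_\lambda\max_i\Big(|\theta_i|+\frac1N\sum_j\big(|\theta_{ij}|+|\partial_j\theta_i|+|\partial_i\theta_j|\big)\Big).
\]
Complex spectral fields are handled through their real and imaginary parts. For a function $g\colon\R\to\R$ and any $C^1$ vector field $v$ on $\cH$, define
\[
\cL_gv=\dv v-\gamma\langle g(X),v\rangle .
\]

Next, for a finite configuration $(x_i)$ of real numbers, put $s(w)=\sum_i(x_i-w)^{-1}$. Call $w$ \emph{rational} if it is nonreal with rational real and imaginary parts. A \emph{test function} is an expression
\begin{equation}\label{e:test}
\Phi=s(w_1)\cdots s(w_p)\,\big(1+s(\ii)s(-\ii)/L\big)^{-k},
\end{equation}
where the $w_j$ are rational, $p\ge0$, and $k,L$ are positive integers with $2k\ge p+2$. There are countably many test functions. For $b,q\in\C$, define
\[
\cA_w^{b,q}\Phi=\Phi\Big(s(w)^2+b\,s(w)+q+\frac{2-\beta}{\beta}s'(w)\Big)-\frac2\beta\cD_w\Phi,
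\qquad \cD_w=\sum_i\frac1{x_i-w}\,\partial_{x_i}.
\]
We write $\E_E$ for the expectation when $x_i=N(\lambda_i-E)$.

\begin{proof}[Proof of Theorems \ref{t:cond} and \ref{t:pot}]
The limiting measure is semicircular in the first theorem, by \eqref{e:coupling}. It has a density in $L^3$ in the second, by Lemma \ref{l:apriori}. Let $m(E)$ be the boundary value of its Stieltjes transform, so that $\Im m=\pi\rho$, and put $b=-2\Re m$. We claim that for every bounded interval $I$ (with $I\subset(-2,2)$ in the first theorem), every rational $w$, and every test function,
\begin{equation}\label{e:goal}
\int_I\big|\E_E\,\cA_w^{b(E),|m(E)|^2}\Phi\big|\,dE\longrightarrow0 .
\end{equation}
Granting this, every subsequence has a further subsequence along which, for almost every $E$, the integrand tends to zero for all $w$ and $\Phi$. At each such $E$ with $\rho(E)>0$, Proposition \ref{p:crit} shows that the points $\pi\rho(E)N(\lambda_i-E)$ converge to $\Sine$. Dominated convergence then gives both theorems.

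To prove \eqref{e:goal}, let $g$ be smooth with bounded derivative, and set
\[
q_g(E)=\int\frac{g(x)-g(E)}{x-E}\,\rho(x)\,dx .
\]
Lemma \ref{l:field} supplies spectral fields $\theta$ with $\|\theta\|_*\le C(\log N)^3$ such that
\begin{equation}\label{e:reduce}
\int_I\big|\E_E\,\cA_w^{g(E),q_g(E)}\Phi\big|\,dE\le \frac{2}{N^2}\,|\E\,\cL_g\theta|+o(1).
\end{equation}
For Theorem \ref{t:cond} we take $g(x)=x$. Then $g=b$ and $q_g=1=|m|^2$ on $(-2,2)$. By Proposition \ref{p:cond}, the right side of \eqref{e:reduce} is at most $C(\log N)^{3-20/6}+o(1)$, which proves \eqref{e:goal}.

For Theorem \ref{t:pot} we take $g\in C_c^\infty(\R)$. Lemmas \ref{l:field} and \ref{l:apriori} show that $\E N^{-1}\sum_i|\theta_i|^4\le C$, with $C$ independent of $g$. By Proposition \ref{p:pot}, the right side of \eqref{e:reduce} is then at most $C\|g-b\|_{L^2(\rho)}+o(1)$. Since $\Phi$ and $\Phi s(w)$ are bounded by \eqref{e:phibd}, the upper limit in \eqref{e:goal} is at most
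\begin{equation}\label{e:gerr}
C\|g-b\|_{L^2(\rho)}+C\int_I\big(|g-b|+\big|q_g-|m|^2\big|\big)\,dE .
\end{equation}
The Hilbert transform is bounded on $L^3$, so $b\in L^3$, and we may let $g\to b$ in $L^3$. Then $g\to b$ in $L^2(\rho)$, and $g\rho\to b\rho$ in $L^{3/2}$. Write $\mathcal C[u]$ for the boundary value from above of $\int u(x)(x-z)^{-1}dx$. Identity \eqref{e:hilbert} with $\phi(x)=(x-z)^{-1}$ gives $\mathcal C[b\rho]=-m^2$. Therefore, in $L^{3/2}$,
\[
q_g=\mathcal C[g\rho]-gm\longrightarrow -m^2-bm=|m|^2 .
\]
So \eqref{e:gerr} can be made arbitrarily small, and \eqref{e:goal} follows.
\end{proof}

\section{Convex conditioning}\label{s:cond}

In this section $K\subset\cH$ is closed and convex, $\G(K)\ge e^{-\delta N^2}$ for some $\delta\in[N^{-1},1]$, and $X$ has law $\G(\,\cdot\mid K)$. We write $\cL$ for $\cL_g$ with $g(x)=x$. Without the conditioning, $\E\cL v$ would vanish. The main result of the section is that it remains small on spectral fields.

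\begin{prop}\label{p:cond}
There is an absolute constant $C$ such that every spectral field satisfies
\[
|\E\,\cL\theta|\le C\delta^{1/6}N^2\|\theta\|_* .
\]
\end{prop}

The idea is to replace $\theta$ by a nearby field that takes its values in $K$, for which the boundary term has a sign. We build this field by adding a large Gaussian noise to $\theta$ and projecting onto $K$. The noise hides the eigenvectors of $X$ from the projection.

\subsection{Preliminaries}

Let $\U(N)$ be $SO(N)$ if $\beta=1$ and $U(N)$ if $\beta=2$. We write $\KL$ for relative entropy and $d_2$ for the quadratic Wasserstein distance in the Hilbert--Schmidt norm. We use the following known inequalities.

\begin{lem}\label{l:transport}
\emph{(i)} Every probability measure $\nu$ on $\cH$ satisfies $d_2(\nu,\G)^2\le2\gamma^{-1}\KL(\nu\,|\,\G)$.

\emph{(ii)} Let $\mathsf h$ be Haar measure on $\U(n_1)\times\dots\times\U(n_r)$, where all $n_j\ge n_*\ge3$, and let $\nu=p\,\mathsf h$ be a probability measure. With an absolute constant $C$,
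\[
d_2(\nu,\mathsf h)^2\le\frac C{n_*}\KL(\nu\,|\,\mathsf h),\qquad
\KL(\nu\,|\,\mathsf h)\le\frac C{n_*}\int|\nabla\log p|^2\,d\nu ,
\]
where the second inequality is for positive Lipschitz $p$.
\end{lem}

Part (i) is Talagrand's inequality \cite{Tal}. The logarithmic Sobolev inequality in (ii) is \cite[Theorem 5.16]{Mec}, together with tensorization, and it implies the transport inequality by \cite{OV}.

The law of $X$ has relative entropy at most $\delta N^2$ with respect to $\G$. By (i), it can be coupled with a matrix $X'$ of law $\G$ so that
\begin{equation}\label{e:coupling}
\E|X-X'|^2\le C\delta N .
\end{equation}
When $\delta\to0$, the Hoffman--Wielandt inequality then gives the semicircle law for $X$. Since $\E|X'|^2=n/\gamma$ and $\E|\tr X'|\le C$, we also obtain
\begin{equation}\label{e:moments}
\E|X|^2\le CN,\qquad n-\gamma\E|X|^2\le C\sqrt\delta N^2,\qquad \E|\tr X|\le C\sqrt\delta N .
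\end{equation}

\begin{lem}\label{l:inward}
If $F\colon\cH\to K$ is a $C^1$ map with bounded derivative, then $\E\,\cL F\le C\sqrt\delta N^2$.
\end{lem}

\begin{proof}
The set $K$ has positive measure, so it has nonempty interior and a Lipschitz boundary. At a boundary point $x$ with outer normal $\nu$, convexity gives $\langle F(x)-x,\nu\rangle\le0$. Applying the divergence theorem on $K$ to $e^{-\gamma|x|^2/2}(F(x)-x)$ gives $\E\cL F\le n-\gamma\E|X|^2$. Now use \eqref{e:moments}.
\end{proof}

Let $\Pi$ be the nearest-point projection onto $K$, and put $Z(y)=y-\Pi(y)$. Then $Z$ is the gradient of the convex function $\frac12\dist(y,K)^2$, and it is $1$-Lipschitz. Its derivative $R(y)$ exists almost everywhere and is a symmetric operator on $\cH$ with $0\le R(y)\le 1$. From now on $\Gamma$ has law $\G$ and is independent of $X$. Since $|Z(X')|\le|X'-X|$, the bound \eqref{e:coupling} gives
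\begin{equation}\label{e:Z0}
\E|Z(\Gamma)|^2\le C\delta N .
\end{equation}

\subsection{Decoupling the eigenvectors}

\begin{lem}\label{l:decouple}
Let $\theta$ be a real spectral field with $\tr\theta=0$ and $\|\theta\|_*\le1$. Let $t\in[\sqrt\delta,1]$ and $s\in[0,t]$, and set $Y=\Gamma+s\theta(X)$ and $R=R(Y)$. Then
\[
\E\big|\tr_{\cH}(R\,D\theta(X))\big|\le CtN^2,\qquad \E|R\,\theta(X)|^2\le CtN,
\]
where $\tr_\cH$ is the trace of an operator on $\cH$.
\end{lem}

\begin{proof}
We first show that $R$ has small trace. We have $|\theta|\le\sqrt N$, so $|Z(Y)|\le|Z(\Gamma)|+t\sqrt N$. Gaussian integration by parts in $\Gamma$ and \eqref{e:Z0} give
\begin{equation}\label{e:trR}
\E\tr_\cH R=\gamma\,\E\langle\Gamma,Z(Y)\rangle\le CtN^2 .
\end{equation}

Next we compare the eigenvectors with Haar measure. Write $X=U\Lambda U^*$, where $\Lambda=\operatorname{diag}(\lambda)$ and $U\in\U(N)$ is uniform among the possible choices. Given $X$, the matrix $Y$ is a translate of $\Gamma$. Hence the law of $(X,Y)$ has relative entropy at most
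\[
\delta N^2+\frac\gamma2s^2\,\E|\theta|^2\le Ct^2N^2
\]
with respect to $\G\otimes\G$. Under $\G\otimes\G$, the matrix $U$ is Haar distributed and independent of $(\lambda,Y)$. By the chain rule, the conditional law of $U$ given $(\lambda,Y)$ has expected relative entropy at most $Ct^2N^2$ with respect to Haar measure. By Lemma \ref{l:transport}(ii), we can construct a Haar matrix $U'$, independent of $(\lambda,Y)$, with
\begin{equation}\label{e:UU}
\E|U-U'|^2\le Ct^2N .
\end{equation}

Write $R[T]=\langle T,RT\rangle$. Since $0\le R\le1$, every $T\in\cH$ satisfies
\begin{equation}\label{e:split}
R[UTU^*]\le2R[U'TU'^*]+2|UTU^*-U'TU'^*|^2 .
\end{equation}
Conjugation acts irreducibly on the traceless matrices, and $R$ is a function of $Y$. So if $T$ is a function of $\lambda$, separating its scalar and traceless parts gives
\begin{equation}\label{e:haar}
\E\big[R[U'TU'^*]\,\big|\,\lambda,Y\big]\le C\,\frac{\tr_\cH R}{N^2}\,|T|^2+C\,\frac{(\tr T)^2}{N}.
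\end{equation}

Take $T=\operatorname{diag}(\theta_i)$. It is traceless, and the last term of \eqref{e:split} is at most $8|U-U'|^2$. Since $|R\theta|^2\le R[\theta]$, the second claim follows from \eqref{e:trR}--\eqref{e:haar}.

For the first claim, let $T$ run over the standard orthonormal basis of $\cH$. For $i\le j$, let $R_{ij}$ be the sum of $R[UTU^*]$ over the at most two basis elements supported on the entries $(i,j)$ and $(j,i)$. Positivity of $R$ gives $|\langle u_iu_i^*,R\,u_ju_j^*\rangle|\le\frac12(R_{ii}+R_{jj})$. The description of $D\theta$ in Section \ref{s:proof} therefore yields
\[
|\tr_\cH(R\,D\theta)|\le\sum_{i\le j}\omega_{ij}R_{ij},
\]
where $\omega_{ij}=|\theta_{ij}|$ for $i\ne j$ and $\omega_{ii}=\frac12\sum_j(|\partial_j\theta_i|+|\partial_i\theta_j|)$. These weights are symmetric functions of $(i,j)$, depend only on $\lambda$, and satisfy $\sum_j\omega_{ij}\le N$ for every $i$. For a basis element attached to $(i,j)$, the last term of \eqref{e:split} is at most $C(|u_i-u_i'|^2+|u_j-u_j'|^2)$, where $u_i'$ is the $i$th column of $U'$. Summing, we find
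\[
\E\sum_{i\le j}\omega_{ij}R_{ij}\le C\,\E\tr_\cH R+CN+CN\,\E|U-U'|^2\le CtN^2 .\qedhere
\]
\end{proof}

Only the row sums of $\omega$ entered this estimate. The weights may be concentrated on neighboring eigenvalues, which is why the lemma reaches the microscopic scale in a single step.

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{p:cond}]
We may assume that $\theta$ is real and $\|\theta\|_*\le1$. Let $c=N^{-1}\sum_i\theta_i$. Then $|c|\le1$ and $|\partial_jc|\le1$, so the scalar field $cI$ has $\|cI\|_*\le3$. By \eqref{e:moments},
\[
|\E\,\cL(cI)|=\Big|\E\Big[\sum_j\partial_jc-\gamma c\tr X\Big]\Big|\le C\sqrt\delta N^2 .
\]
After subtracting $cI$ and dividing by $4$, we may assume in addition that $\tr\theta=0$.

Let $t=\delta^{1/3}$ and define
\[
F(x)=\E\,\Pi\big(\Gamma+t\theta(x)\big)=t\theta(x)-\bar Z(x),\qquad \bar Z(x)=\E\,Z\big(\Gamma+t\theta(x)\big).
\]
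The field $F$ is $C^1$ with bounded derivative. It takes values in $K$, because it is an average of points of $K$. By Lemma \ref{l:inward},
\begin{equation}\label{e:main}
t\,\E\cL\theta\le C\sqrt\delta N^2+\E\dv\bar Z-\gamma\,\E\langle X,\bar Z\rangle .
\end{equation}
We have $\dv\bar Z(x)=t\,\E\tr_\cH\big(R(\Gamma+t\theta(x))\,D\theta(x)\big)$, so Lemma \ref{l:decouple} bounds the second term on the right by $Ct^2N^2$. Further,
\[
\bar Z(x)=\E Z(\Gamma)+\int_0^t\E\,R\big(\Gamma+s\theta(x)\big)\theta(x)\,ds .
\]
By \eqref{e:Z0} and Lemma \ref{l:decouple}, $(\E|\bar Z(X)|^2)^{1/2}\le C(\sqrt\delta+t^{3/2})\sqrt N$. With \eqref{e:moments}, this bounds the last term of \eqref{e:main} by $C(\sqrt\delta+t^{3/2})N^2$. Dividing by $t$, we obtain $\E\cL\theta\le C\delta^{1/6}N^2$. The same bound holds for $-\theta$.
\end{proof}

\section{Convex potentials}\label{s:pot}

We now work under the hypotheses of Theorem \ref{t:pot}. Write $V=V_N$ and $A=\nabla V(X)$, which exists almost surely, and define the mean force on the $i$th eigenvalue by
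\[
a_i=\E[u_i^*Au_i\mid\lambda].
\]
For random arrays indexed by $i$, put $(y,z)=\E N^{-1}\sum_iy_iz_i$ and $\|y\|_p^p=\E N^{-1}\sum_i|y_i|^p$. Then $\|a\|_2\le C$ by \eqref{e:fisher}. The density of $X$ lies in $W^{1,1}(\cH)$, so every spectral field with $\|\theta\|_*<\infty$ satisfies
\begin{equation}\label{e:ibp}
\E\dv\theta=\gamma\,\E\langle A,\theta\rangle=\gamma N\,(a,\theta).
\end{equation}
The main result of this section says that $a_i$ may be replaced here by $b(\lambda_i)$, where $b=-2\Re m$ as before.

\begin{prop}\label{p:pot}
Let $\theta=\theta^{(N)}$ be spectral fields with $\|\theta\|_*\le\sqrt N$ and $\|\theta\|_4\le C_0$. Then, for every $g\in C_c^\infty(\R)$,
\[
\limsup_{N\to\infty}N^{-2}|\E\,\cL_g\theta|\le C_0\,\|g-b\|_{L^2(\rho)} .
\]
\end{prop}

\subsection{\emph{A priori} estimates}

The next lemma is a finite-$N$ version of Voiculescu's relation between free Fisher information and the $L^3$ norm of the density \cite{Voi}.

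\begin{lem}\label{l:apriori}
For every $c>0$ there is $C$ such that
\[
\E\int_\R(\Im m_N(E+\ii\eta))^3\,dE\le C\qquad\text{for all }\eta\ge c/N.
\]
The limit of $\mu_N$ has a density $\rho\in L^3(\R)$.
\end{lem}

\begin{proof}
Abbreviate $m_N=m_N(E+\ii\eta)$ and $G=(X-E-\ii\eta)^{-1}$, and set
\[
Q=\int(\Re m_N)^2\Im m_N\,dE,\qquad \theta=\int\Re m_N\,\Im G\,dE .
\]
Since $\int m_N^3\,dE=0$ by Cauchy's theorem, we have $\int(\Im m_N)^3dE=3Q$. The field $\theta$ has components $\theta_i=\pi\Re m_N(\lambda_i+2\ii\eta)$, so $\|\theta\|_*<\infty$. Jensen's inequality gives $|\theta|^2\le\pi NQ$. By \eqref{e:div},
\[
\dv G=-\tfrac\beta2N^2m_N^2-(1-\tfrac\beta2)Nm_N' .
\]
We also have $|m_N'|\le\eta^{-1}\Im m_N$, and the derivative of $m_N$ in the direction $\Im G$ is at most $\eta^{-2}\Im m_N$ in absolute value. As $\int\Im m_N\,dE=\pi$, it follows that
\[
\dv\theta=-\beta N^2Q+O\big(N\eta^{-1}\sqrt Q+\eta^{-2}\big).
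\]
Now \eqref{e:ibp} and \eqref{e:fisher} give $\E Q\le C\sqrt{\E Q}+C$. Since $Q\le\pi\eta^{-2}$, we conclude that $\E Q\le C$. By Fatou's lemma, the Poisson integrals of the limiting measure are bounded in $L^3$, which proves the last claim.
\end{proof}

Since $\rho\in L^1\cap L^3$ and $b(x)=2\,\mathrm{p.v.}\!\int\rho(y)(x-y)^{-1}dy$, the antisymmetry of the Hilbert transform gives, for smooth $\phi$ with $\phi$ and $\phi'$ bounded,
\begin{equation}\label{e:hilbert}
\iint\frac{\phi(x)-\phi(y)}{x-y}\,\rho(x)\rho(y)\,dx\,dy=\int b\,\phi\,\rho\,dx .
\end{equation}

\subsection{Oscillation of the force}

Fix a positive integer $T$. For $\ell=2^{-k}$, partition $[-T,T)$ into half-open intervals of length $\ell$, called \emph{cells}. If $\lambda_i$ lies in a cell, let $a_i^\ell$ be the average of $a_j$ over the indices $j$ with $\lambda_j$ in that cell. Otherwise let $a_i^\ell=a_i$. The following lemma is the only place in this section where convexity is used.

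\begin{lem}\label{l:osc}
For every $\kappa>0$ there is a finite set of dyadic lengths, all smaller than $\kappa$, such that for every large $N$ one of them satisfies $\|a-a^\ell\|_1\le\kappa$.
\end{lem}

\begin{proof}
Let $J$ be a large power of $2$ and $M$ a large integer. We group the cells into \emph{windows} of length $\eta=J^2\ell$. We consider $M$ consecutive dyadic values of $\ell$, all so small that $\ell<\kappa$, $\eta\le1$, and
\begin{equation}\label{e:shift}
\int|\rho(x+J\ell)-\rho(x)|\,dx\le J^{-1}.
\end{equation}
Write $A_{ij}=u_i^*Au_j$. For any $d\ge0$, the sum of $(d/\eta)^2$ over dyadic $\eta\ge d$ is at most $2$. So by \eqref{e:fisher}, one of our $M$ values of $\ell$ satisfies
\begin{equation}\label{e:pigeon}
\E\sum_{i,j:\,|\lambda_i-\lambda_j|\le\eta}\frac{(\lambda_i-\lambda_j)^2}{\eta^2}\,|A_{ij}|^2\le\frac{CN}M .
\end{equation}
We fix this value. A window is \emph{heavy} if it contains at least $\eta N/J$ eigenvalues.

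\smallskip\noindent\emph{Step 1: a permutation that detects the oscillation.}
In a cell containing $r$ eigenvalues, set $\sigma_i=1$ for the $\lfloor r/2\rfloor$ indices with the largest $a_i$, and $\sigma_i=-1$ for the $\lfloor r/2\rfloor$ indices with the smallest $a_i$. Set $\sigma_i=0$ for all remaining indices. The sum of $\sigma_ia_i$ over a cell is the sum of the absolute deviations of the $a_i$ from their median. Hence
\begin{equation}\label{e:median}
\|a-a^\ell\|_1\le2\,(a,\sigma).
\end{equation}

Whenever two cells $B$ and $B+J\ell$ lie in the same heavy window, match as many indices with $\sigma_i=1$ in $B$ as possible with indices having $\sigma_j=-1$ in $B+J\ell$. Let $\tau$ be the product of the resulting disjoint transpositions. It is a function of $\lambda$, and every matched index satisfies $|\lambda_{\tau(i)}-\lambda_i-J\ell\sigma_i|\le\ell$.

An index with $\sigma_i\neq0$ can remain unmatched for three reasons. Its window may not be heavy, which accounts for a proportion at most $2T/J$ of the indices. It may lie in one of the first or last $J$ cells of its window. These cells have total length at most $4T/J$, and so have $\rho$-mass at most $C(T/J)^{2/3}$ because $\rho\in L^3$. Finally, the cells $B$ and $B+J\ell$ may contain different numbers of eigenvalues. By \eqref{e:shift} and the convergence of $\mu_N$, this accounts for an expected proportion at most $J^{-1}+o(1)$. Therefore the array $y_i=(\lambda_{\tau(i)}-\lambda_i)/(J\ell)$ satisfies
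\begin{equation}\label{e:ysigma}
\|y-\sigma\|_2\le C_TJ^{-1/3}+o(1).
\end{equation}

\smallskip\noindent\emph{Step 2: permuting the eigenvalues barely changes the law.}
Condition on $\lambda$, on the spectral subspace of each heavy window, and on the spectral projections of all other eigenvalues. Then
\[
X=U_0O\Lambda O^*U_0^*,
\]
where $U_0$ is fixed and $O$ is block diagonal. It lies in the product of the groups $\U(n_j)$, where the $n_j$ count the eigenvalues in the heavy windows. Since Lebesgue measure is invariant under conjugation, we may take the conditional law $\nu$ of $O$ to have density $p\propto e^{-\gamma V(U_0O\Lambda O^*U_0^*)}$ with respect to Haar measure $\mathsf h$. Differentiating, we find that $|\nabla\log p|^2$ is the sum of $\gamma^2(\lambda_i-\lambda_j)^2|A_{ij}|^2$ over the pairs in a common heavy window. Lemma \ref{l:transport}(ii) with $n_*=\eta N/J$ and \eqref{e:pigeon} give
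\[
\E\,d_2(\nu,\mathsf h)^2\le C\Big(\frac J{\eta N}\Big)^2\gamma^2\eta^2\frac NM\le\frac{CJ^2N}M .
\]

Choose a signed permutation matrix $P$ in the product group with $P\Lambda P^*=\operatorname{diag}(\lambda_{\tau(i)})$. Right multiplication by $P$ is an isometry that preserves $\mathsf h$. So the law of $OP$ is also at distance $d_2(\nu,\mathsf h)$ from $\mathsf h$. By the triangle inequality, we can construct $O'$ with conditional law $\nu$ and $\E|OP-O'|^2\le CJ^2N/M$. Define
\[
X'=U_0O'\Lambda O'^*U_0^*,\qquad X^\tau=U_0OP\Lambda P^*O^*U_0^*=\sum_i\lambda_{\tau(i)}u_iu_i^* .
\]
Then $X'$ has the same law as $X$. On each window $\Lambda$ is within $\eta$ of a scalar, so $|X^\tau-X'|\le2\eta|OP-O'|$.

\smallskip\noindent\emph{Step 3: convexity.}
We have $\langle A,X'-X\rangle\le V(X')-V(X)$. The right side has mean zero, since $V(X)$ is integrable under a log-concave law. Hence
\[
NJ\ell\,(a,y)=\E\langle A,X^\tau-X\rangle\le\E\langle A,X^\tau-X'\rangle\le C\eta JNM^{-1/2}.
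\]
Thus $(a,y)\le CJ^2M^{-1/2}$. With \eqref{e:median} and \eqref{e:ysigma}, this gives
\[
\|a-a^\ell\|_1\le CJ^2M^{-1/2}+C_TJ^{-1/3}+o(1).
\]
We choose $J$ large, and then $M$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{p:pot}]
By \eqref{e:ibp}, $\E\cL_g\theta=\gamma N(a-g(\lambda),\theta)$, and $\gamma\le N$. Fix $T$ and $\kappa$, and let $\ell$ be given by Lemma \ref{l:osc}. Since $\|a^\ell\|_2\le\|a\|_2\le C$, interpolation gives $\|a-a^\ell\|_{4/3}\le C\sqrt\kappa$. So
\begin{equation}\label{e:c1}
|(a-a^\ell,\theta)|\le CC_0\sqrt\kappa .
\end{equation}
The length $\ell$ takes finitely many values, so we may treat it as fixed as $N\to\infty$. Every expression below pairs a quantity bounded in $L^2$ with one bounded in $L^4$. By H\"older's inequality, discarding events of probability $\epsilon$ or index sets of expected proportion $\epsilon$ then costs $O(\epsilon^{1/4})$.

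For a bounded function $\phi$, put
\[
\alpha_\phi=\frac1N\sum_i\phi(\lambda_i)a_i,\qquad t_\phi=\frac1N\sum_i\phi(\lambda_i)\theta_i .
\]
Suppose first that $\phi\in C_c^\infty$, and apply \eqref{e:ibp} to the field $t_\phi\,\phi(X)$. The derivative of $t_\phi$ in the direction $\phi(X)$ is $O(N\|\theta\|_*)=o(N^2)$. By \eqref{e:div} and \eqref{e:hilbert}, $(\gamma N)^{-1}\dv\phi(X)$ is bounded and converges in probability to $\int b\phi\rho$. Hence
\begin{equation}\label{e:c2}
\E\Big[t_\phi\Big(\alpha_\phi-\int b\phi\rho\Big)\Big]\longrightarrow0 .
\end{equation}
As $\rho$ has no atoms, \eqref{e:c2} extends by approximation to the indicator function of a cell $B$. We write $\alpha_B$ and $t_B$ in this case.

A cell $B$ contributes $\E[t_B\alpha_B/\mu_N(B)]$ to $(a^\ell,\theta)$. If $\rho(B)=0$, this is $o(1)$. Otherwise we may replace $\mu_N(B)$ by $\rho(B)$, and then $\alpha_B$ by $\int_Bb\rho$ using \eqref{e:c2}. Let $b^\ell$ equal $\rho(B)^{-1}\int_Bb\rho$ on each cell with $\rho(B)>0$, and $0$ elsewhere. We have shown that
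\[
|(a^\ell-b^\ell(\lambda),\theta)|\le CC_0\,\rho(\R\setminus[-T,T])^{1/4}+o(1).
\]
Also, $|(b^\ell(\lambda)-g(\lambda),\theta)|\le C_0\|b^\ell-g\|_{L^2(\rho)}+o(1)$. We combine these two bounds with \eqref{e:c1}, let $\kappa\to0$, and then let $T\to\infty$. In this limit $b^\ell\to b$ in $L^2(\rho)$, by the martingale convergence theorem.
\end{proof}

\section{Microscopic loop equations}\label{s:loop}

This section proves the two remaining results used in Section \ref{s:proof}. Set $\langle x\rangle=(1+x^2)^{1/2}$, so that $\Im s(\ii)=\sum_i\langle x_i\rangle^{-2}$. For fixed nonreal $w$, the quantities $|x-w|$ and $\langle x\rangle$ are comparable. Hence, for fixed nonreal $w$ and $w'$,
\begin{equation}\label{e:sbd}
|s(w)|+|s'(w)|+|\cD_ws(w')|\le C|s(\ii)| .
\end{equation}
It follows that every test function satisfies
\begin{equation}\label{e:phibd}
|\Phi|+\langle x_i\rangle^2\,|\partial_{x_i}\Phi|\le C\,(1+|s(\ii)|)^{-2}.
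\end{equation}
In particular, $\cA^{b,q}_w\Phi$ is bounded by $C(1+|b|+|q|)$.

\subsection{Choice of the spectral field}

\begin{lem}\label{l:field}
Suppose that $\mu_N$ converges in probability to $\rho(x)\,dx$. Fix a bounded interval $I$, a rational $w$, a test function $\Phi$, and a smooth $g$ with bounded derivative. There are complex spectral fields $\theta=\theta^{(N)}$ satisfying \eqref{e:reduce} and
\[
\|\theta\|_*\le C(\log N)^3,\qquad \frac1N\sum_i|\theta_i|^4\le C\,\|\Im m_N(\cdot+w/N)\|_{L^3},
\]
where $C$ does not depend on $g$.
\end{lem}

\begin{proof}
Throughout, $x_i=N(\lambda_i-E)$. Let $\Omega=\sum_i\langle x_i\rangle^{-1}$. For each $i$,
\begin{equation}\label{e:log}
\int_IN\langle x_i\rangle^{-1}dE\le C\log N .
\end{equation}
By Markov's inequality, the set of $E\in I$ with $\Omega\ge(\log N)^2$ has measure at most $C/\log N$. Let $\chi$ be a smooth cutoff that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\Psi=\chi(\Omega/(\log N)^2)\,\Phi$. Since $|\partial_{x_i}\Omega|\le\langle x_i\rangle^{-2}$, the function $\Psi$ also satisfies \eqref{e:phibd}.

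Choose a deterministic function $h$ with $|h|=1$ such that $h(E)\,\E_E\cA_w^{g(E),q_g(E)}\Phi\ge0$. Define
\[
\theta(X)=\int_Ih(E)\,\Psi\,(X-E-w/N)^{-1}\,dE,\qquad\text{so that}\qquad
\theta_i=\int_Ih(E)\,\Psi\,\frac N{x_i-w}\,dE .
\]
By \eqref{e:log}, $|\theta_i|\le C\log N$. By \eqref{e:phibd},
\[
|\theta_{ij}|+|\partial_j\theta_i|\le C\int_I\mathbf 1\{\Omega\le2(\log N)^2\}\,\frac{N^2}{\langle x_i\rangle\langle x_j\rangle}\,dE .
\]
Summing over either index and using \eqref{e:log} again proves the bound on $\|\theta\|_*$.

For the second bound, note that $\theta_i=F(\lambda_i-w/N)$, where $F$ is the Cauchy transform of a bounded function supported in $I$. By the theorem of M.~Riesz, $F$ has bounded norm in the Hardy space $H^6$ of either half-plane. The subharmonic function $|F|^4$ is dominated by the Poisson integral of its boundary values. Therefore
\[
\frac1N\sum_i|\theta_i|^4\le\frac1\pi\int|F(x)|^4\,|\Im m_N(x+w/N)|\,dx\le C\,\|\Im m_N(\cdot+w/N)\|_{L^3}.
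\]

Finally, \eqref{e:div} gives
\[
\cL_g\theta=-\frac\beta2N^2\int_Ih(E)\Big[\Psi\Big(s(w)^2+\frac{2-\beta}\beta s'(w)+\sum_i\frac{g(\lambda_i)}{x_i-w}\Big)-\frac2\beta\cD_w\Psi\Big]dE ,
\]
and
\[
\sum_i\frac{g(\lambda_i)}{x_i-w}=g(E)s(w)+\frac1N\sum_i\frac{g(\lambda_i)-g(E)}{\lambda_i-E-w/N}.
\]
The summands in the last term are uniformly bounded, and $\rho$ has no atoms. So this term converges in probability to $q_g(E)$ for every $E$. The expression in square brackets is bounded, both with $\Psi$ and with $\Phi$ in its place, and the two versions agree unless $\Omega\ge(\log N)^2$. Hence
\[
-\frac2{\beta N^2}\,\E\cL_g\theta=\int_Ih(E)\,\E_E\cA_w^{g(E),q_g(E)}\Phi\,dE+o(1).
\]
By the choice of $h$, this proves \eqref{e:reduce}.
\end{proof}

\subsection{Identification of the limit}

A Nevanlinna function is a holomorphic function on the upper half-plane with nonnegative imaginary part. We extend it to the lower half-plane by $s(\bar w)=\overline{s(w)}$. It is called \emph{particle-generated} if the measure in its Nevanlinna representation is a locally finite sum of unit point masses. We use the following theorem of Bourgade and Huang \cite[Theorem 1.5]{BH}, which they prove for all rational $\beta>0$.

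\begin{thm}\label{t:BH}
Let $s$ be a random particle-generated Nevanlinna function such that $s(w)$ has finite moments of all orders. Suppose that for all $p\ge0$ and all nonreal $w,w_1,\dots,w_p$,
\[
\E\Big[\Big(s(w)^2+1+\frac{2-\beta}\beta s'(w)\Big)\prod_{j=1}^ps(w_j)
+\frac2\beta\sum_{j=1}^p\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}\prod_{l\ne j}s(w_l)\Big]=0 .
\]
Then the poles of $s$ have the law of $\Sine$.
\end{thm}

\begin{prop}\label{p:crit}
Fix $m$ with $\Im m>0$, and let $b=-2\Re m$ and $q=|m|^2$. Consider a sequence of finite random configurations $(x_i)$ such that $\E\,\cA_w^{b,q}\Phi\to0$ for every rational $w$ and every test function $\Phi$. Then $\sum_i\delta_{x_i\Im m}$ converges in distribution to $\Sine$ in the vague topology.
\end{prop}

\begin{proof}
Write $\xi=s(\ii)$, and fix an integer $k\ge2$. Take $w=\ii$ and
\[
\Phi=\xi^{k-2}\,\bar\xi^{\,k}\,\psi_L,\qquad \psi_L=(1+|\xi|^2/L)^{-k}.
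\]
The gradient of $\psi_L$ with respect to $\xi$ is at most $C\psi_L/(1+|\xi|)$, uniformly in $L\ge1$. By \eqref{e:sbd},
\[
\cA_\ii^{b,q}\Phi=|\xi|^{2k}\psi_L+O\big((1+|\xi|)^{2k-1}\psi_L\big),
\]
again uniformly in $L$. The hypothesis and Young's inequality give
\[
\limsup_{N\to\infty}\E\Big(\frac{|\xi|^2}{1+|\xi|^2/L}\Big)^k\le C_k ,
\]
with $C_k$ independent of $L$. The function of $|\xi|$ inside the expectation is increasing, and it tends to $|\xi|^{2k}$ as $L\to\infty$. So $\xi$ is tight, and every limit in distribution has finite moments of all orders.

By \eqref{e:sbd}, the functions $s$ are then tight for locally uniform convergence. Let $s$ now denote a subsequential limit. Locally uniform convergence of Nevanlinna functions implies vague convergence of their representing measures, so $s$ is particle-generated. By \eqref{e:sbd}, each $s(w)$ has all moments.

For a finite configuration we have
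\[
\cD_ws(w')=-\partial_{w'}\frac{s(w)-s(w')}{w-w'} .
\]
By the chain rule, this expresses $\cA_w^{b,q}\Phi$ as a bounded continuous functional of $s$. Its expectation therefore vanishes in the limit. We let $L\to\infty$ in \eqref{e:test}, using dominated convergence, and extend to all nonreal points by continuity. This gives the equations of Theorem \ref{t:BH}, with $s^2+1$ replaced by $s^2+bs+q=(s-m)(s-\bar m)$. By linearity, the function
\[
\tilde s(w)=\frac{s(w/\Im m)-\Re m}{\Im m}
\]
satisfies these equations exactly. It is particle-generated, and its poles are those of $s$ multiplied by $\Im m$. Theorem \ref{t:BH} identifies every subsequential limit as $\Sine$.
\end{proof}

\section{Convex bodies and linear constraints}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{c:body}]
Let $\|\cdot\|_K$ be the Minkowski functional of $K=K_N$. It is convex and $(c\sqrt N)^{-1}$-Lipschitz. For fixed $L\ge2$, the convex potential
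\[
V(X)=\frac{nL}\gamma\,\big(\|X\|_K-1\big)_+
\]
satisfies $|\nabla V|\le CL\sqrt N$, and hence \eqref{e:fisher}. Let $X^L$ have density proportional to $e^{-\gamma V}$. Conditioned on lying in $K$, it is uniform on $K$. In polar coordinates,
\[
\frac{\P(X^L\notin K)}{\P(X^L\in K)}=\int_1^\infty nr^{n-1}e^{-nL(r-1)}\,dr\le\frac1{L-1}.
\]
So the laws of $X^L$ and $X_N$ are within $1/(L-1)$ in total variation. Moreover, $X^L/\|X^L\|_K$ and $X_N/\|X_N\|_K$ have the same law, and both denominators tend to $1$ in probability. Thus $X^L$ and $X_N$ have the same limiting spectral measure. Theorem \ref{t:pot} applies to $X^L$, and it bounds the upper limit in Definition \ref{d:univ} for $X_N$ by $1/(L-1)$. Now let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lin}]
Let $k$ be the codimension of $S_N$. Let $B$ be a closed centered cube of side $N^{-5}$ in the orthogonal complement of the directions of $S_N$, and put $K'=K_N+B$. This set is closed and convex. Since $\G$ is a product measure with respect to the orthogonal decomposition,
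\[
\G(K')\ge\G_S(K_N)\exp\big(-Ck\log N-\gamma\dist(0,S_N)^2-1\big)\ge\exp\big(-N^2/(\log N)^{20}\big).
\]
So Theorem \ref{t:cond} applies to $K'$. A sample from $\G(\,\cdot\mid K')$ is the sum of a sample from $\G_S(\,\cdot\mid K_N)$ and an element of $B$. The latter has norm at most $N^{-4}$. By Weyl's inequality, it affects neither the limit of $\mu_N$ nor the limit of the rescaled point processes.
\end{proof}

\end{document}
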